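\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\sfh}{\mathsf h}
\newcommand{\Hf}{H_{\mathrm f}}
\newcommand{\const}{\mathrm{const}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Tr}{Tr}

\title{Localisation and bulk-boundary correspondence\\ for disordered topological phases of interacting fermions}
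\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that topological insulators and superconductors of classes $A$ and $D$ withstand weak interactions in the presence of disorder that closes the spectral gap. The disorder consists of dilute impurities of arbitrary bounded strength, together with a minute, exponentially decaying random perturbation of the many-body couplings. By a multi-scale analysis on Fock space, we prove in every dimension that the ground state is almost surely unique, rapidly clustering, and insensitive to boundary conditions. No hypothesis on the many-body spectrum is made. In two dimensions, the Kubo conductance equals the Chern number of the clean free system, while for a random potential of large support the density increases strictly with the chemical potential. This establishes integer quantum Hall plateaux for interacting electrons. If the Chern number is non-zero, then every charge-conserving short-range boundary, interacting or not, produces a near-crossing of many-body levels under flux insertion which is absent in the bulk.
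\end{abstract}

\section{Introduction}

Topological quantum matter owes its standing to a remarkable experimental fact: certain response coefficients of dirty, interacting electron systems are integers, to very many digits. The mathematical theory meant to account for this has grown along two separate lines. One deals with the dirt, the other with the interactions.

On the first line, it was understood early by Laughlin \cite{Lau} and Halperin \cite{Hal} that disorder is what makes the quantum Hall effect visible. It fills the gap with localised states, which can be populated without changing the conductance. The result is a \emph{plateau}, that is, an interval of densities on which the conductance is a fixed integer. For free fermions this picture was proved by Bellissard--van Elst--Schulz-Baldes \cite{BES} and Aizenman--Graf \cite{AG}. Bulk-boundary correspondence was established by Kellendonk--Richter--Schulz-Baldes \cite{KRS} in a spectral gap, and by Elgart--Graf--Schenker \cite{EGS} in a mobility gap. Alldridge--Max--Zirnbauer \cite{AMZ} proved it for gapped disordered systems in all classes of the Tenfold Way. They chose their Nambu space setting with an eye to interactions, and their paper is our point of departure. More recent advances, all for free fermions, include the homotopy classification of Chung--Shapiro \cite{CS} and the results of Stoiber \cite{Sto} and Becker--Yang \cite{BY} on mobility gaps.

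The second line begins with Niu--Thouless--Wu \cite{NTW} and Avron--Seiler \cite{AS}, who expressed the many-body Hall conductance as a Berry curvature. Its quantisation was proved by Hastings--Michalakis \cite{HM} under the assumption of a spectral gap; see also \cite{BBDF,KS}. Giuliani--Mastropietro--Porta \cite{GMP} treated weakly interacting clean insulators directly. That the gap of a free system survives weak interactions was shown by Hastings \cite{H19} and De Roeck--Salmhofer \cite{DS}.

However, a gapped system is incompressible. Its density does not respond to the chemical potential, so it exhibits no plateau. To obtain one, it is necessary to control an interacting ground state that has localised excitations of arbitrarily low energy. Whether localisation survives interactions is an old question \cite{FA}, and rigorous answers are scarce. Hastings \cite{H10} derived Hall quantisation from a postulated many-body mobility gap. Mastropietro \cite{Mas} proved ground-state localisation for a chain with a strong quasi-periodic potential. Imbrie \cite{Imb} treated all eigenstates of a strongly disordered spin chain, assuming a bound on level attraction. To our knowledge, a Hall plateau has not been established for any interacting system.

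In the present paper, we join the two lines. We start from any gapped, finite-range, periodic free-fermion Hamiltonian of class $A$ or $D$, in any dimension. To this we add a weak short-range interaction, weak disorder everywhere, and a small density of strong impurities. We prove that the ground state is localised (Theorem \ref{thm:loc}). In two dimensions, we deduce quantisation of the Kubo conductance and a form of bulk-boundary correspondence (Theorem \ref{thm:hall}), and we show that the conductance has a plateau (Corollary \ref{cor:plateau}). The method also gives ground-state localisation for the interacting Anderson model at strong disorder, again in any dimension (Corollary \ref{cor:strong}).

One feature of the model should be pointed out at once. In all of these results, the disorder includes a random perturbation of \emph{every} coupling allowed by symmetry. This perturbation decays exponentially, at any prescribed large rate, in the size of the coupling. At impurity density $\delta$, its overall strength may be as small as $\exp(-\delta^{-c})$. It serves to exclude accidental degeneracies, and it replaces an assumption of Imbrie's type by a short proof. We do not settle the case in which the potential alone is random.

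In Section \ref{sec:model}, we define the model and prove a many-body substitute for Wegner's estimate \cite{Weg}. It rests on the concavity of the ground-state energy, and is a relative of the isolation lemma of Mulmuley--Vazirani--Vazirani \cite{MVV}. Rapidly decaying auxiliary random parameters were used for a similar purpose, in single-particle problems, by Chulaevsky \cite{Chu}.

In Section \ref{sec:nf}, we introduce our replacement for a spectral gap. It is an operator inequality with a position-dependent gap, paired with a metric in which the regions of small gap have been shrunk to points. The resulting decay lengths are nearly logarithmic in the inverse gap, whereas those obtained from Lieb--Robinson bounds are linear in it. We use the exponential weights of Combes--Thomas \cite{CT} and an energy comparison in the spirit of Bachmann--De Roeck--Donvil--Fraas \cite{BDDF}. Small terms are removed by local unitary perturbation theory \cite{DFFR,BHM}, stopped at a high finite order as in \cite{ADHH}.

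Section \ref{sec:imp} deals with the impurities. They are switched on cluster by cluster, at larger and larger scales. The probabilistic bookkeeping follows the multi-scale analysis of Fröhlich--Spencer \cite{FS} and von Dreifus--Klein \cite{vDK}. The key point is that a resonant cluster can be detected by an observable whose support has volume only \emph{linear} in the scale (Proposition \ref{prp:res}).

The main results are stated and proved in Section \ref{sec:main}. There, the topology of the free system is removed by adjoining a decoupled opposite copy, a device we take from \cite{H19}. In Section \ref{sec:disc}, we discuss the scope and the limitations of the results.

\section{Interacting bulk systems with disorder}\label{sec:model}

\subsection{Local observables, interactions, and circuits}

Let $\Lambda$ be $\Z^d$ or the torus $\Lambda_L=(\Z/L\Z)^d$, with the maximum distance $|x-y|$. We write $B(x,r)$ for closed balls and $Z^{+r}$ for the $r$-neighbourhood of a set $Z$. Connectedness refers to nearest-neighbour bonds. Every site carries $m$ fermionic modes, and $q_x$ is the number of particles at $x$. The field operators in $Z$ generate the algebra $\cA_Z$.

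By \emph{charge} we mean the particle number in class $A$, and its parity in class $D$. An operator is \emph{neutral} if it commutes with the total charge. Neutral operators are even, so they commute with all operators of disjoint support. States may be mixed, and Hamiltonians act on the whole Fock space. The lowest eigenvalue of $H$ is denoted by $E(H)$.

\begin{definition}[Interactions]
An \emph{interaction} is a family $\Phi=(\Phi_Z)$ of neutral Hermitian operators $\Phi_Z\in\cA_Z$, indexed by finite sets $Z$. The sets with $\Phi_Z\neq0$ are its \emph{labels}. We also write $\Phi$ for the sum $\sum_Z\Phi_Z$. For a pseudo-metric $\rho$ on $\Lambda$, we put
\[
\|\Phi\|_\rho=\sup_x\sum_{Z\ni x}\|\Phi_Z\|\,e^{\diam_\rho Z}.
\]
For a number $a\ge0$, the symbol $\|\Phi\|_a$ refers to $\rho(x,y)=a|x-y|$.
\end{definition}

The same notation is used for skew-Hermitian families. Diameters without a subscript refer to $|x-y|$. In a commutator of interactions, $[\Phi_Z,\Psi_{Z'}]$ receives the label $Z\cup Z'$, and it vanishes unless $Z$ meets $Z'$. Hence, if all labels have at most $v$ sites, then
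\begin{equation}\label{eq:comm}
\|[\Phi,\Psi]\|_\rho\le4v\,\|\Phi\|_\rho\|\Psi\|_\rho .
\end{equation}

\begin{definition}[Circuits]
A \emph{layer} is a product of neutral unitaries, called \emph{gates}, with disjoint supports. Its range is the largest diameter of a support, or $1$ if that is larger. A \emph{circuit} is a finite product of layers, and its \emph{range} is the sum of their ranges.
\end{definition}

Conjugation by a circuit of range $\ell$ maps $\cA_Z$ into $\cA_{Z^{+\ell}}$.

\subsection{The model}

As in \cite{AMZ}, we describe free fermions on the real Nambu space spanned by the Majorana fields $c_\alpha$, normalised by $c_\alpha^2=1$. Let
\[
\Hf=\tfrac i4\sum\nolimits_{\alpha,\beta}\sfh_{\alpha\beta}\,c_\alpha c_\beta
\]
be neutral, where $\sfh$ is real, skew, translation-invariant, and of finite range. We include in $\Hf$ a chemical potential $\mu$, which ranges over a compact interval $I$ inside the gap. By a choice of the unit of energy, $|\sfh|\ge2$ for all $\mu\in I$. The free ground state is the quasi-particle vacuum determined by $J=\sfh|\sfh|^{-1}$. It may be topologically non-trivial.

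For a finite set $Z$, let $e,e'$ run over pairs of occupation basis vectors in $Z$ of equal charge. Let $(O_{Z,i})$ be the basis of the neutral Hermitian elements of $\cA_Z$ formed by the operators $|e\rangle\langle e|$, $|e\rangle\langle e'|+\mathrm{h.c.}$ and $i|e\rangle\langle e'|+\mathrm{h.c.}$ There are at most $4^{m|Z|}$ of them, and each has norm one. A neutral Hermitian contraction has coefficients of modulus at most one in this basis.

\begin{definition}[Disordered interacting Hamiltonian]\label{def:model}
We consider
\[
H=\Hf+V+\sum\nolimits_xW_x+\tau G,
\]
where $\tau>0$ and the terms are as follows.
\begin{enumerate}
\item[(i)] $V$ is a translation-invariant interaction with $\|V\|_1<\infty$.
\item[(ii)] The $W_x\in\cA_{B(x,M)}$ are translates of independent copies of a random neutral Hermitian operator of norm at most $M$.
\item[(iii)] $G_Z=e^{-\kappa|Z|}\sum_i\xi_{Z,i}O_{Z,i}$ for connected $Z$, and $G_Z=0$ otherwise. The $\xi_{Z,i}$ are uniform on $[-1,1]$, and independent of each other and of the $W_x$. The number $\kappa$ is fixed, and large enough that $\|G\|_1\le1$.
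\end{enumerate}
The torus Hamiltonian $H_L$ is formed in the same way on $\Lambda_L$, from the terms of diameter at most $L/10$.
\end{definition}

We regard $W_x$ as a variable attached to $x$, and $\xi_{Z,i}$ as attached to a fixed site of $Z$. In infinite volume, a state $\vphi$ is called \emph{stable in $B$} if
\[
\vphi(A^*[H,A])\ge0\qquad(A\in\cA_B).
\]
A \emph{ground state} is a state that is stable in every finite set. Ground states exist by compactness. Observe that a ground state of any Hamiltonian that differs from $H$ only outside $B$ is stable in $B$.

\subsection{A many-body Wegner estimate}

States of almost minimal energy need not be close to each other. The following proposition says that, as a rule, only large observables can tell them apart. It is the only place where the term $\tau G$ is used.

\begin{proposition}\label{prp:wegner}
There is a constant $C=C(d,m,\kappa)$ with the following property. Let $x\in\Lambda_L$, $1\le s\le L/10$, and $\eta>0$. Consider the event that there exist a connected set $Z\ni x$ with $|Z|\le s$, a neutral $A\in\cA_Z$ with $0\le A\le1$, and states $\vphi_0,\vphi_1$ such that
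\[
\vphi_0(H_L),\,\vphi_1(H_L)\le E(H_L)+\eta,\qquad\vphi_0(A)-\vphi_1(A)\ge\tfrac14 .
\]
Its probability is at most $e^{Cs}\eta/\tau$.
\end{proposition}

\begin{proof}
On the event, the values of $\vphi_0$ and $\vphi_1$ on some $O=O_{Z,i}$ differ by at least $c=4^{-ms-1}$. There are at most $e^{Cs}$ pairs $(Z,i)$. Fix one of them, and freeze all variables other than $u=\tau e^{-\kappa|Z|}\xi_{Z,i}$.

The ground-state energy $E(u)$ is concave and $1$-Lipschitz on $\R$. Put $w=4\eta/c$. Using one of the two states as a trial state at $u+w$ and the other at $u-w$, we get
\[
2E(u)-E(u+w)-E(u-w)\ge wc-2\eta=2\eta .
\]
The left-hand side is non-negative for all $u$, and its integral is $-w^2\int E''\le2w^2$. So the values of $u$ in question have Lebesgue measure at most $16\eta/c^2$. The density of $u$ is at most $e^{\kappa s}/\tau$, and the claim follows.
\end{proof}

\section{Coercivity and normal forms}\label{sec:nf}

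In this section and the next, $\Lambda=\Lambda_L$. No estimate will depend on $L$ or on the number of modes per site.

\subsection{Coercive interactions}

\subsubsection{Reference states}

A \emph{reference state} is a choice, at every site $x$, of a neutral minimal projection $1-n_x\in\cA_{\{x\}}$. We put
\[
\Pi_Y=\prod_{y\in Y}(1-n_y),\qquad Q_Y=1-\Pi_Y,\qquad N_Y=\sum_{y\in Y}n_y,\qquad\cH_Y=\operatorname{ran}\Pi_{Y^c},
\]
so that $Q_Y\le N_Y$. Let $\Omega$ be a unit vector in the range of $\Pi_\Lambda$, and write $\langle A\rangle=\langle\Omega,A\Omega\rangle$. We identify $\cA_Y$ with the algebra of all operators on $\cH_Y$.

The \emph{compression} of an even operator $A$ to $Y$ is the even element $A^Y\in\cA_Y$ determined by $\Pi_{Y^c}A\Pi_{Y^c}=A^Y\Pi_{Y^c}$. Compression is positive and unital, and it does not enlarge supports. Let $k_i\in\cA_Y$ be the matrix units that take the vectors of a charge eigenbasis of $\cH_Y$ to $\Omega$. Then
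\begin{equation}\label{eq:kraus}
A^{Y^c}=\sum\nolimits_ik_i^*Ak_i,\qquad\sum\nolimits_ik_i^*k_i=1 .
\end{equation}

An interaction $D$ is \emph{adapted} if $D_Z=Q_ZD_ZQ_Z$ for all $Z$. In this case, $\pm D_Z\le\|D_Z\|Q_Z$, and hence $\pm D\le\|D\|_0N_\Lambda$. Compressions of adapted terms are adapted.

\begin{definition}[Coercivity]
Let $D$ be adapted, let $\gamma:\Lambda\to(0,1]$, and let $\rho$ be a pseudo-metric. Write $\Gamma_Y=\sum_{y\in Y}\gamma(y)n_y$. The triple $(D,\gamma,\rho)$ is \emph{coercive} if $D\ge\Gamma_\Lambda$ and
\begin{equation}\label{eq:S}
\sum_{Z\ni x}\|D_Z\|\bigl(e^{\diam_\rho Z}-1\bigr)\le\tfrac18\gamma(x)\qquad(x\in\Lambda).
\end{equation}
\end{definition}

Thus, $\gamma(x)$ may be tiny, provided that the terms at $x$ have $\rho$-diameter zero. The compression $D^B$ is again coercive, as an interaction on $B$. By convexity, dividing $\rho$ by a factor $a\ge1$ divides the left-hand side of \eqref{eq:S} by at least $a$.

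\subsubsection{Two consequences of coercivity}

\begin{lemma}[Decay of the resolvent]\label{lem:agmon}
Let $(D,\gamma,\rho)$ be coercive and $Z\subseteq B$. Let $\phi\in\cH_Z$ be orthogonal to $\Omega$, and let $\psi\in\cH_B$ be the solution of $D^B\psi=\phi$ orthogonal to $\Omega$. Define the operator $F=\max_{y\in B}\rho(y,Z)\,n_y$. Then
\[
\|e^F\psi\|\le2\|\phi\|/\min\gamma .
\]
\end{lemma}

\begin{proof}
We may assume that $B=\Lambda$. On the range of $Q_{Z'}$, write $F=F_0+F_1$, where
\[
F_0=\max\Bigl\{\rho(Z',Z),\ \max_{y\notin Z'}\rho(y,Z)n_y\Bigr\}.
\]
Then $F_0$ commutes with $D_{Z'}$, and $0\le F_1\le\diam_\rho Z'$. Consequently, $e^FD_{Z'}e^{-F}-D_{Z'}$ lives on the range of $Q_{Z'}$ and has norm at most $\|D_{Z'}\|(e^{\diam_\rho Z'}-1)$. By \eqref{eq:S}, we have $\operatorname{Re}(e^FDe^{-F})\ge\frac78\Gamma_\Lambda$. Evaluate this inequality on $e^F\psi\perp\Omega$, and use $e^F\phi=\phi$.
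\end{proof}

The next lemma shows that a perturbation of any size affects the low-energy states only in its vicinity.

\begin{lemma}[Cutting]\label{lem:cut}
\leavevmode
\begin{enumerate}
\item[(a)] Let $D$ be adapted, $p:\Lambda\to[0,1]$, and $Y_z=\{p>z\}$. With $\osc_Zp=\max_Zp-\min_Zp$,
\[
D\ge\int_0^1\bigl(D^{Y_z}+D^{Y_z^c}\bigr)\,dz-3\sum\nolimits_Z\|D_Z\|\,(\osc_Zp)\,Q_Z .
\]
\item[(b)] Let $(D,\gamma,\rho)$ be coercive, $h\ge2$, and $Y\subseteq\Lambda$. Put $\hat Y=\{\rho(\cdot,Y)<h\}$ and $p=(e^{-\rho(\cdot,Y)}-e^{-h})_+$. Let $H=\const+D+R+W$, where $R$ is an interaction and $W$ is any neutral Hermitian operator supported outside $\hat Y$. Then
\[
H-E(H)\ \ge\ \int_0^1\bigl(H-H^{Y_z^c}\bigr)\,dz\ \ge\ \tfrac12\Gamma_Y-|\hat Y|\bigl(e^{-h}+2\|R\|_0\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The difference $D_Z-D_Z^{Y_z}-D_Z^{Y_z^c}$ vanishes unless $Z$ meets both $Y_z$ and its complement. This happens for a set of $z$ of measure $\osc_Zp$. In any case, the difference is at least $-3\|D_Z\|Q_Z$.

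(b) The first inequality holds because compression is positive and unital. Since $Y_z\subseteq\hat Y$, the term $W$ drops out of the integrand, and $R$ contributes at most $2|\hat Y|\|R\|_0$. Compressing $D\ge\Gamma_\Lambda$ gives $D^{Y_z}\ge\Gamma_{Y_z}$, and therefore $\int D^{Y_z}dz\ge\sum_xp(x)\gamma(x)n_x$.

The function $\log(p+e^{-h})$ is $1$-Lipschitz for $\rho$. Hence
\[
\osc_Zp\le\bigl(e^{\diam_\rho Z}-1\bigr)\bigl(\min\nolimits_Zp+e^{-h}\bigr),
\]
and $\osc_Zp=0$ unless $Z$ meets $\hat Y$. By \eqref{eq:S}, the error term in (a) is at most $\frac38\sum_xp(x)\gamma(x)n_x+e^{-h}|\hat Y|$. Finally, $\frac58p\ge\frac12$ on $Y$.
\end{proof}

\subsection{Normal forms}

The multi-scale analysis will be carried out for the following class of systems. Put $K=40d$ and $\epsilon=1/(5K+5)$. Fix $\theta_0\in(0,\frac14]$. Throughout, $t_0$ is assumed to be large in terms of $d$ and $\theta_0$, and $s_*\ge t_0$.

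\begin{definition}[Resonant sites]
A site $x$ is \emph{$s$-resonant} for $H$ if there are a connected set $Z\ni x$ with $|Z|\le s$, a neutral $A\in\cA_Z$ with $0\le A\le1$, and two states of energy at most $E(H)+e^{-s\log s}$ whose values on $A$ differ by at least $\frac12$.
\end{definition}

\begin{definition}[Admissible systems]\label{def:adm}
A random Hamiltonian $H=D_0+V+\sum_{x\in X_0}W_x$ on $\Lambda_L$, with a reference state, is \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(A1)] The triple $(D_0,1,\theta_0|\cdot|)$ is coercive, its labels have diameter at most $t_0^2$, and $\|D_0\|_0\le e^{t_0/100}$.
\item[(A2)] $\|V\|_{4\theta_0}\le e^{-t_0}$.
\item[(A3)] $W_x\in\cA_{B(x,s_*)}$ is neutral Hermitian, $\|W_x\|\le s_*$, and $\PP(x\in X_0)\le s_*^{-44d^2}$.
\item[(A4)] There are independent variables attached to the sites. Each term, each $n_x$, and each event $\{x\in X_0\}$ depends only on those within distance $s_*$ of its label or site.
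\item[(A5)] $\PP(x\text{ is $s$-resonant})\le e^{-s}$ for all $x$ and all $s_*\le s\le L^{1/2}$.
\end{enumerate}
\end{definition}

We introduce the scales
\[
t_{k+1}=t_k^{1+\epsilon},\qquad\ell_k=t_k^{1+\epsilon-\epsilon^2/2},\qquad\theta_k=128^{-k}\theta_0,
\]
and consider only those orders $k$ for which $t_k\le L^{0.45}$. Let $V^{\le\ell}$ and $V^{>\ell}$ collect the terms of $V$ of diameter at most $\ell$ and larger than $\ell$, respectively.

\begin{definition}[Normal form]
A \emph{normal form of order $k$} consists of a set $X_k\subseteq X_0$, a circuit $U_k$ of range at most $\ell_k$, a reference state, a coercive triple $(D_k,\gamma_k,\rho_k)$, and an interaction $R_k$, such that
\[
U_k^*\Bigl(D_0+V^{\le\ell_k}+\sum_{x\in X_0\setminus X_k}W_x\Bigr)U_k=\const+D_k+R_k .
\]
We require that all labels have diameter at most $t_k^2$, and that
\begin{gather}
\gamma_k\ge e^{-t_k/100},\qquad\|D_k\|_0\le e^{t_k/100},\qquad\|R_k\|_{\rho_k}\le e^{-t_k},\label{eq:N1}\\
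\theta_k\bigl(|x-y|-\ell_k\bigr)\le\rho_k(x,y)\le\theta_0|x-y| .\label{eq:N2}
\end{gather}
\end{definition}

Thus, $X_k$ is the set of impurities that have not yet been switched on. A normal form of order zero is given by $U_0=1$ and $R_0=V^{\le\ell_0}$.

In passing from $k$ to $k+1$, we abbreviate
\[
t=t_k,\quad\ell=\ell_k,\quad\theta=\theta_k,\quad T=t_{k+1},\quad r=\ell_{k+1}/20 .
\]
We write $a\lesssim b$ if $a\le t^Cb$, and $a\ll b$ if $a\le t^{-c}b$, where $C,c>0$ depend only on $d$. Since $t_0$ is large, $\theta^{-1}\le t^{\epsilon^2/10}$ for all $k$. This gives
\begin{equation}\label{eq:scales}
t/\theta\ \ll\ \ell\ \ll\ T\ \ll\ T^2/(t\theta)\ \ll\ r\ \ll\ t^2 .
\end{equation}
By \eqref{eq:N2}, a $\rho_k$-ball of radius $\lesssim1$ has $\lesssim1$ sites. Factors $\lesssim1$ are negligible against $e^{ct}$.

The term of $U_k^*V^{>\ell}U_k$ that comes from $V_Z$ has the label $Z^{+\ell}$, whose diameter is at most $3\diam Z$. So (A2) implies
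\begin{equation}\label{eq:tail}
\|U_k^*V^{>\ell}U_k\|_{\rho_k}\lesssim e^{-\theta_0\ell},\qquad\text{whence}\qquad\|U_k^*V^{>\ell}U_k\|_{\rho_k}\le e^{-t}.
\end{equation}

\subsection{Improving the accuracy}

Suppose that a normal form of order $k$ is given. In this subsection, we write $D=D_k$, $\rho=\rho_k$, $\|\cdot\|'=\|\cdot\|_{\rho/4}$, and $r'=\lceil30T/\theta\rceil$.

\begin{lemma}\label{lem:hom}
Let $R$ be an interaction whose labels have $\rho$-diameter at most $20T$. Then
\[
R+[D,S]=\const+\Delta+R',
\]
where $S$ is skew-Hermitian with labels of diameter at most $r'$, the interaction $\Delta$ is adapted, the labels of $\Delta$ and $R'$ have diameter at most $3t^2$, and
\[
\|S\|'\lesssim e^{t/100}\|R\|',\qquad\|\Delta\|'\lesssim e^{t/50}\|R\|',\qquad\|R'\|'\lesssim e^{-0.9t}\|R\|' .
\]
\end{lemma}

\begin{proof}
Consider a single term $A=R_Z$. Put $Z_n=\{\rho(\cdot,Z)\le n\}$ and $h=\lceil2t\rceil$. Let $\psi\in\cH_{Z_h}$ be the solution of
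\[
D^{Z_h}\psi=-(A-\langle A\rangle)\Omega,\qquad\psi\perp\Omega .
\]
It has the same charge as $\Omega$. Decompose $\psi=\sum_{n=0}^h\psi_n$, where $\psi_0=\Pi_{Z_0^c}\psi$ and $\psi_n=(\Pi_{Z_n^c}-\Pi_{Z_{n-1}^c})\psi$. Let $S_n\in\cA_{Z_n}$ act on $\cH_{Z_n}$ as $|\psi_n\rangle\langle\Omega|-|\Omega\rangle\langle\psi_n|$. By Lemma \ref{lem:agmon},
\[
\|S_n\|=\|\psi_n\|\lesssim e^{t/100}e^{-n}\|A\| .
\]

Put $\Theta=A-\langle A\rangle+\sum_n[D,S_n]$, which is supported in $Z_h^{+t^2}$. We have $\Theta\Omega=(A-\langle A\rangle)\Omega+D\psi$, so $\Pi_{Z_h^c}\Theta\Omega=0$. Hence, the compression $\Theta^{Z_n}$ annihilates $\Omega$ for every $n\le h$.

A non-zero commutator $[D_{Z'},S_i]$ is supported in $Z_n$ unless $i+\diam_\rho Z'>n$. Since $\|D\|_\rho\le\|D\|_0+1$ by \eqref{eq:S}, it follows that
\[
\|\Theta-\Theta^{Z_n}\|\le4\sum_{i=0}^h|Z_i|\,\|D\|_\rho\,e^{i-n}\|S_i\|\lesssim e^{t/50}e^{-n}\|A\| .
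\]
Therefore, $\Theta_0=\Theta^{Z_0}$ and $\Theta_n=\Theta^{Z_n}-\Theta^{Z_{n-1}}$ have norm $\lesssim e^{t/50}e^{-n}\|A\|$. They are adapted for $n\le h$. We give $\Theta_n$ the label $Z_n\cap Z_h^{+t^2}$, whose $\rho$-diameter is at most $\diam_\rho Z+2n$.

Now sum over $Z$. The $S_n$ make up $S$, the $\Theta_n$ with $n\le h$ make up $\Delta$, and those with $n>h$ make up $R'$. The weight in $\|\cdot\|'$ costs a factor $e^{n/2}$. The original labels $Z$ that contribute at a given site all meet a ball with $\lesssim1$ sites. This gives the norm bounds. The bounds on the diameters follow from \eqref{eq:N2}.
\end{proof}

\begin{proposition}\label{prp:acc}
There is a circuit $U'$ of range $\ll r$ such that, with $\tilde U=U_kU'$,
\[
\tilde U^*\Bigl(D_0+V^{\le\ell_{k+1}}+\sum_{x\in X_0\setminus X_k}W_x\Bigr)\tilde U=\const+\tilde D+\tilde R,
\]
and the following statements hold.
\begin{enumerate}
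\item[(i)] With $\tilde\gamma=\gamma_k/2$ and $\tilde\rho=\rho_k/8$, the triple $(\tilde D,\tilde\gamma,\tilde\rho)$ is coercive. Its labels have diameter at most $r$, and $\|\tilde D\|_0\le2e^{t/100}$.
\item[(ii)] The labels of $\tilde R$ have diameter at most $4t^2$, and $\|\tilde R\|_{\tilde\rho}\le e^{-2T}$.
\item[(iii)] $\|U'^*AU'-A\|\le e^{-0.9t}\|A\|$ whenever $A\in\cA_Z$ and $\diam Z\le t^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Add to $R_k$ the conjugates by $U_k$ of the terms of $V$ with diameter in $(\ell,\ell_{k+1}]$. By \eqref{eq:tail}, the result $R$ satisfies $\|R\|'\le2e^{-t}$. We perform $\lceil6T/t\rceil$ rounds. In each of them, the Hamiltonian has the form $\const+D+\Delta+R+R^\sharp$, with $\Delta$ adapted. Initially, $\Delta=R^\sharp=0$.

A round begins by moving the terms of $R$ with $\rho$-diameter larger than $20T$ into $R^\sharp$. Then we apply Lemma \ref{lem:hom} to $R$. Partition the torus into boxes with sides between $4r'$ and $8r'$. Colour them with $3^d$ colours, so that boxes of equal colour are at distance at least $4r'$. Assign each term of $S$ to a box that it meets, and exponentiate the sum of the terms in each box. The gates of one colour form a layer. We conjugate by the product of these $3^d$ layers, expanding each conjugation into its commutator series.

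The total range of all rounds is $O(r'T/t)$, which is $\ll r$ by \eqref{eq:scales}. Each label that occurs lies within this distance of a label of diameter at most $3t^2$. So all diameters remain below $4t^2$, and \eqref{eq:comm} applies with $v\lesssim1$.

The conjugate of $D+\Delta+R$ equals $D+\Delta+R+[D,S]$, up to an interaction of norm
\[
\lesssim\|S\|'\bigl(\|S\|'\|D\|'+\|\Delta\|'+\|R\|'\bigr).
\]
We add the adapted part of $R+[D,S]$ to $\Delta$, and we call the remaining terms the new $R$. By induction and Lemma \ref{lem:hom}, the bound on $\|R\|'$ improves by a factor $e^{-t/2}$ in each round, while $\|\Delta\|'\le e^{-0.9t}$ throughout. The labels of $R^\sharp$ can only grow under conjugation, and $\|R^\sharp\|'\le1$ throughout. The norms $\|S\|'$ of all rounds have a sum $\lesssim e^{-0.99t}$, which gives (iii).

Let $\tilde D$ consist of the terms of $D+\Delta$ with $\rho$-diameter at most $20T$. By \eqref{eq:N2}, these have diameter at most $r$. All the other terms, together with $R$ and $R^\sharp$, form $\tilde R$. On labels of $\rho$-diameter larger than $20T$, passing from $\rho/4$ to $\rho/8$ gains a factor $e^{-5T/2}$. This proves (ii).

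Finally, $\tilde D\ge\Gamma_\Lambda-2e^{-0.9t}N_\Lambda\ge\frac12\Gamma_\Lambda$. The left-hand side of \eqref{eq:S} for $\tilde D$ and $\tilde\rho$ is at most $\gamma_k/64+e^{-0.9t}\le\tilde\gamma/8$. This proves (i).
\end{proof}

\section{The view from the impurities}\label{sec:imp}

\subsection{Switching on isolated clusters}

We keep the notation of Proposition \ref{prp:acc}, and we put $g=e^{-T/200}$. Join two points of $X_k$ if their distance is at most $\ell_{k+1}=20r$. The connected components of the resulting graph are called \emph{clusters}.

\begin{definition}[Ripe and accepted clusters]
A cluster $\cC$ is \emph{ripe} if $t\ge s_*$ and $\diam\cC\le2K\ell$. In this case, we choose a centre $x_\cC\in\cC$, write $B_\cC(a)=B(x_\cC,a)$, and define
\[
W_\cC=\sum_{x\in\cC}\tilde U^*W_x\tilde U,\qquad H_\cC=\tilde D^{B_\cC(5r)}+W_\cC .
\]
The ripe cluster $\cC$ is \emph{accepted} if the two lowest eigenvalues of $H_\cC$ on $\cH_{B_\cC(5r)}$, counted with multiplicity, differ by at least $g$. Otherwise it is \emph{rejected}. We let $X_{k+1}$ be $X_k$ with the accepted clusters removed.
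\end{definition}

By \eqref{eq:scales}, $W_\cC$ is supported in $B_\cC(r)$, and $\|W_\cC\|\lesssim1$. Moreover, sets at distance at least $r$ have $\tilde\rho$-distance at least $10T$. We apply Lemma \ref{lem:cut}(b) on $B_\cC(5r)$, with $h=10T$. It gives
\begin{equation}\label{eq:cluster}
H_\cC-E(H_\cC)\ge\tfrac12\tilde\Gamma_{B_\cC(5r)\setminus B_\cC(2r)}-e^{-9T}.
\end{equation}
We call $B_\cC(2r)$ the \emph{core} of $\cC$.

\begin{proposition}\label{prp:absorb}
There is a normal form of order $k+1$ with the set $X_{k+1}$.
\end{proposition}

\begin{proof}
\emph{The gates.} Let $\cC$ be accepted, and write $B=B_\cC(5r)$. The ground state of $H_\cC$ is simple, so it has a definite charge. By \eqref{eq:cluster}, it is within $e^{-4T}$ of its normalised projection $\psi$ onto $\cH_{B_\cC(2r)}$.

Inside the core, replace the reference state by an occupation basis state with the charge of $\psi$. Let $U_\cC\in\cA_{B_\cC(2r)}$ be a neutral unitary that takes the new reference vector to $\psi$. Do this for all accepted clusters, and put $U_{k+1}=\tilde U\prod_\cC U_\cC$. Its range is at most $20r$. From now on, $n_x$ and $Q_Z$ refer to the new reference state. They are unchanged away from the cores.

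\emph{The new interactions.} The terms of $\tilde D$ that avoid all cores commute with the gates and remain adapted. The others are collected in the operators
\[
\Theta_\cC=U_\cC^*\Bigl(W_\cC+\sum_{Z\cap B_\cC(2r)\neq\emptyset}\tilde D_Z\Bigr)U_\cC-E(H_\cC)\ \in\ \cA_{B_\cC(3r)} .
\]
The terms of $\tilde D^B$ that avoid the core annihilate $\psi$. Therefore,
\[
\|\Theta_\cC\Pi_{B_\cC(3r)}\|=\|(H_\cC-E(H_\cC))\psi\|\le e^{-3T}.
\]
So $\Theta_\cC$ differs by at most $2e^{-3T}$ from the adapted operator $\Theta'_\cC=Q_{B_\cC(3r)}\Theta_\cC Q_{B_\cC(3r)}$.

Let $D_{k+1}$ consist of the $\Theta'_\cC$ and the terms of $\tilde D$ that avoid all cores. Let $R_{k+1}$ consist of the $\Theta_\cC-\Theta'_\cC$ and the conjugates of the terms of $\tilde R$. In the latter, each label is enlarged by the cores that it meets.

\emph{The new metric and gap function.} Let $\rho_{k+1}$ be the largest pseudo-metric below $\tilde\rho/8$ for which each ball $B_\cC(3r)$ has diameter zero. Put $\gamma_{k+1}=e^{-T/100}$ on the cores and $\gamma_{k+1}=\tilde\gamma/8$ elsewhere. The only term of $D_{k+1}$ at a site of a core is $\Theta'_\cC$, and it has $\rho_{k+1}$-diameter zero. So \eqref{eq:S} holds at every site. The bounds \eqref{eq:N1} and the bound on the diameters of labels are immediate.

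For \eqref{eq:N2}, note that the collapsed balls have diameter at most $6r$ and mutual distance at least $14r$. Consider a chain from $x$ to $y$ through distinct collapsed balls. Let $a_0,\dots,a_n$ be the lengths of the pieces between them, so that $|x-y|\le\sum a_i+6rn$. The inner pieces satisfy $a_i-\ell\ge\frac12(a_i+6r)$. Hence $\sum(a_i-\ell)_+\ge\frac12(|x-y|-8r)$, and
\[
\rho_{k+1}(x,y)\ge\frac{\theta}{128}\bigl(|x-y|-8r\bigr).
\]

\emph{The lower bound.} The compression $D_{k+1}^B$ annihilates the new reference vector. It is within $2e^{-3T}$ of $U_\cC^*(H_\cC-E(H_\cC))U_\cC$. Since $\cC$ is accepted, it follows that $D_{k+1}^B\ge\frac g2Q_B$. By \eqref{eq:cluster}, we also have
\[
D_{k+1}^B\ge\tfrac12\tilde\Gamma_{B\setminus B_\cC(2r)}-3e^{-3T}Q_B .
\]
Average the two bounds, and use $N_{B_\cC(2r)}\le|B|\,Q_B$. This gives
\begin{equation}\label{eq:one}
D_{k+1}^B\ge\tfrac14\tilde\Gamma_{B\setminus B_\cC(2r)}+e^{-T/100}N_{B_\cC(2r)} .
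\end{equation}

To combine the clusters, apply Lemma \ref{lem:cut}(a) to $D_{k+1}$ with
\[
p=\Bigl(1-\tfrac13\tilde\rho\bigl(\cdot,\textstyle\bigcup_\cC B_\cC(4r)\bigr)\Bigr)_+ .
\]
Then $Y_z$ lies between $\bigcup B_\cC(4r)$ and $\bigcup B_\cC(5r)$. No term meets two of these balls. So $D_{k+1}^{Y_z}$ is bounded below by the sum over $\cC$ of the compressions of \eqref{eq:one}. On the complement, $D_{k+1}^{Y_z^c}=\tilde D^{Y_z^c}\ge\tilde\Gamma_{Y_z^c}$.

Only terms of $\tilde D$ that avoid the cores have $\osc_Zp\neq0$, and $3\osc_Zp\le\diam_{\tilde\rho}Z$. By \eqref{eq:S}, the error term in the lemma is at most $\frac18\sum\tilde\gamma(x)n_x$, where the sum runs over the sites outside the cores. Altogether, $D_{k+1}\ge\sum_x\gamma_{k+1}(x)n_x$.
\end{proof}

We have now constructed normal forms of all orders, for every realisation of the disorder. We agree that all choices are made by fixed measurable rules, from the data in the ball concerned.

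\begin{lemma}\label{lem:local}
The event $\{x\in X_k\}$ depends only on the variables within distance $s_*+t_k^3$ of $x$.
\end{lemma}

\begin{proof}
We show the same, by induction, for the terms, gates, and collapsed balls that contain $x$, and for $n_x$. The pseudo-metric $\rho_k$ is a multiple of the lattice distance with all the earlier balls collapsed. By \eqref{eq:N2}, the set $\{\rho_k(x,\cdot)\le n\}$ is determined by the collapsed balls that meet $B(x,\ell+n/\theta)$. The construction only uses $n\le4t^2$. So each of its $O(T/t)$ operations produces its output at $x$ from input within distance $O(t^2/\theta)$. Since $t^3+O(Tt/\theta)\le T^3$, the claim follows.
\end{proof}

\subsection{Rejected clusters are resonant}

The ball in which a cluster is tested has volume of order $r^d$. This is far too large for (A5) to apply to it. However, most of that ball was already frozen at a much earlier order.

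\begin{proposition}\label{prp:res}
Let $s_*\le t_j$ and $t_j^{4d}\le t_k\le t_j^{5d}$. Suppose that $x$ lies in a cluster that is rejected in the step from $k$ to $k+1$. Suppose also that $X_j\cap B(x,t_k^2)$ is covered by $K$ balls of radius $4t_j^3$. Then $x$ is $s$-resonant for $s=C_1\ell_k$, where $C_1\ge1$ depends only on $d$.
\end{proposition}

\begin{proof}
Let $\cC$ be the cluster and $B=B_\cC(5r)$. Let $\psi_0,\psi_1\in\cH_B$ be orthonormal eigenvectors of $H_\cC$, of definite charge, with eigenvalues at most $E(H_\cC)+g$.

\emph{Step 1. Two states of almost minimal energy.} We have
\[
\tilde H:=\tilde U^*H\tilde U=\const+\tilde D+\tilde R+\tilde U^*V^{>\ell_{k+1}}\tilde U+W_\cC+W',
\]
where $W'$ is supported outside $B_\cC(19r)$. The two small interactions together have $\|\cdot\|_0\le2e^{-2T}$, by the argument for \eqref{eq:tail}.

Let $\vphi$ be a ground state of $\tilde H$. Let $\vphi_a$, for $a=0,1$, be obtained by replacing its restriction to $B$ by $\psi_a$. That is, $\vphi_a=\sum_i\vphi(k_i^*\cdot k_i)$, with $k_i\in\cA_B$ as in \eqref{eq:kraus}, but with target $\psi_a$.

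Put $Y=B_\cC(6r)\setminus B_\cC(4r)$. Lemma \ref{lem:cut}(b), with $h=T$, gives $\vphi(N_Y)\le e^{-T/2}$. Together with \eqref{eq:cluster}, this gives $\vphi_a(N_Y)\le g^{0.9}$. Now $\tilde H$ is the sum of $H_\cC$, an operator supported outside $B$, small terms that meet $B$, and the differences $\tilde D_Z-\tilde D_Z^B$ for the labels $Z$ that cross the boundary of $B$. These differences are adapted and supported in $Y$. As $\vphi_a(H_\cC)\le\vphi(H_\cC)+g$, we conclude that
\begin{equation}\label{eq:near}
\vphi_a(\tilde H)\le E(H)+g^{1/2}\qquad(a=0,1).
\end{equation}

\emph{Step 2. They differ in a ball of radius $O(\ell)$.} By Proposition \ref{prp:acc}(iii), the operator $W_\cC$ is within $e^{-0.8t}$ of $W^0=\sum_{y\in\cC}U_k^*W_yU_k$, which is supported in $B_\cC((2K+2)\ell)$. Hence, $\psi_0$ and $\psi_1$ have energy within $3e^{-0.8t}$ of the minimum for $\tilde D^B+W^0$.

Put $B_1=B_\cC((2K+4)\ell)$. Lemma \ref{lem:cut}(b), with $h=t$, shows that
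\[
\langle\psi_a,N_{B\setminus B_1}\psi_a\rangle\le e^{-t/2}.
\]
Let $P\in\cA_{B_1}$ be the minimal projection given by the vector $\Pi_{B\setminus B_1}\psi_0$. It is neutral, and $\vphi_0(P)-\vphi_1(P)\ge0.9$.

\emph{Step 3. Return to order $j$.} Write $\tilde U=U_jU''U'$, where $U''$ is a circuit of range at most $\ell$. Define states $\chi_a(A)=\vphi_a((U''U')^*AU''U')$. They satisfy \eqref{eq:near} with $U_j^*HU_j$ in place of $\tilde H$. The projection $P'=U''PU''^*$ is supported in $B_2=B_\cC((2K+5)\ell)$. By Proposition \ref{prp:acc}(iii), we have $\chi_0(P')-\chi_1(P')\ge0.8$.

In $U_j^*HU_j$, the impurities of $X_j$ are supported in $X_j^{+2\ell_j}$. Apply Lemma \ref{lem:cut}(b) at order $j$, with $h=t_j$, and use \eqref{eq:tail}. For the reference state of order $j$, we obtain
\[
\chi_a(n_y)\le e^{-t_j/2}\qquad(y\notin X_j^{+4\ell_j}).
\]
Put $Y'=B_2\cap X_j^{+4\ell_j}$. Since $|B_2|$ is bounded by a power of $t_j$,
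\[
\bigl|\chi_a(P')-\chi_a\bigl((P')^{Y'}\bigr)\bigr|\le4\,\chi_a(N_{B_2\setminus Y'})^{1/2}\le0.1 .
\]
Thus, the neutral operator $A=U_j(P')^{Y'}U_j^*$ satisfies $0\le A\le1$. It separates two states of energy at most $E(H)+g^{1/2}$ by at least $\frac12$.

The support of $A$ is covered by $K$ balls of radius $5t_j^3$ that lie within distance $O(\ell)$ of $x$. Each has at most $(11t_j^3)^d\le\ell$ sites. Joining them to $x$ by lattice paths, we obtain a connected set with at most $C_1\ell$ sites. Finally, $g^{1/2}=e^{-T/400}\le e^{-s\log s}$, because $\ell\ll T$.
\end{proof}

\subsection{The density of the remaining impurities}

\begin{theorem}\label{thm:msa}
For an admissible system and any $q>0$, we have $\PP(x\in X_k)\le C_q\,t_k^{-q}$ for all $x$ and $k$. The constant depends only on $q$, $d$, $t_0$, and $s_*$.
\end{theorem}

\begin{proof}
Let $p_k=\max_x\PP(x\in X_k)$, which is a non-increasing sequence. Let $j$ satisfy $t_j\ge s_*$. Let $k$ be the first order with $t_k\ge t_j^{4d}$, and put $n=k+K$. Since $(1+\epsilon)^{K+1}\le\frac54$, we have $t_n\le t_j^{5d}$. The ball $B(x,t_n^2)$ has at most $t_j^{11d^2}$ sites.

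By Lemma \ref{lem:local}, the probability that this ball contains $K+1$ points of $X_j$ at mutual distances larger than $4t_j^3$ is at most $(t_j^{11d^2}p_j)^{K+1}$. Suppose that it does not. Then $X_j\cap B(x,t_n^2)$ splits into at most $K$ groups, each contained in a ball of radius $4t_j^3$.

Assume that $x\in X_n$. For $k\le i\le n$, let $\cC_i$ be the component of $x$ in $X_j$ when points at distance at most $\ell_i$ are joined. It is a union of groups, and its diameter is at most $2K\ell_i$. Among the $K$ inclusions $\cC_k\subseteq\dots\subseteq\cC_n$, at least one is an equality, say $\cC_i=\cC_{i+1}$.

The cluster of $x$ in the step from $i$ to $i+1$ is contained in $\cC_{i+1}=\cC_i$, so it is ripe. Since $x\in X_n$, it is rejected. By Proposition \ref{prp:res}, $x$ is $C_1\ell_i$-resonant. Using (A5), we conclude that
\[
p_n\le\bigl(t_j^{11d^2}p_j\bigr)^{K+1}+Ke^{-t_j}.
\]
If $p_j\le t_j^{-q}$ with $q\ge22d^2$, then the first term is at most $t_j^{-20dq}\le t_n^{-4q}$.

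Start with the first order $j_0$ such that $t_{j_0}\ge s_*$. As $t_{j_0}\le s_*^2$, condition (A3) gives $p_{j_0}\le t_{j_0}^{-22d^2}$. Iterate the passage from $j$ to $n$, to obtain orders $j_0<j_1<\cdots$. The $t_{j_i}$ grow doubly exponentially in $i$. So, for large $t_0$, the term $Ke^{-t_j}$ never prevents the exponent $q$ from being doubled. Hence $p_{j_i}\le t_{j_i}^{-22d^2\cdot2^i}$, and the claim follows by monotonicity.
\end{proof}

\section{Localisation and bulk-boundary correspondence with interactions}\label{sec:main}

We return to the model of Definition \ref{def:model}. Let $H^{\mathrm{aux}}=-\Hf$ act on a second, decoupled copy of the fermions, and write $\mathbf H=H_L+H^{\mathrm{aux}}$. The charge of the doubled system is the total charge of both copies. The symbol $O(L^{-\infty})$ means $O(L^{-q})$ for every $q$.

\begin{theorem}[Localisation of the ground state]\label{thm:loc}
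Given $\Hf$, $I$, $M$, and $\kappa$, there are $\lambda,\delta_0>0$ with the following property. Suppose that
\begin{equation}\label{eq:hyp}
\|V\|_1\le\lambda,\qquad\PP(\|W_0\|>\lambda)\le\delta\le\delta_0,\qquad\exp\bigl(-\delta^{-1/(44d^2)}\bigr)\le\tau\le\lambda .
\end{equation}
Then the following statements hold for every $\mu\in I$.
\begin{enumerate}
\item[(i)] With probability $1-O(r^{-\infty})$, there is a state $\vphi_r$ of $\cA_{B(0,r/2)}$ such that every state $\vphi$ which is stable in $B(0,r)$ satisfies
\[
|\vphi(AA')-\vphi_r(A)\vphi(A')|\le e^{-r^{1/3}}\|A\|\|A'\|\qquad\bigl(A\in\cA_{B(0,r/2)},\ A'\in\cA_{B(0,r)^c}\bigr).
\]
In particular, $H$ almost surely has a unique ground state, and that state is clustering.
\item[(ii)] With probability $1-O(L^{-\infty})$, the ground state of $H_L$ is simple, with a gap of at least $e^{-L^{1/4}}$. Moreover, the ground state of $\mathbf H$ is within $e^{-L^{1/3}}$ of a product state transformed by a circuit of range at most $L^{1/2}$.
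\end{enumerate}
\end{theorem}

To state the second result, let $d=2$ and let the class be $A$. Fluxes through the torus are described by a constant vector potential $a\in\R^2$. A set $Z\subseteq\Lambda_L$ of diameter less than $L/3$ lifts isometrically to $\Z^2$. For neutral $A\in\cA_Z$, we put
\[
A(a)=e^{ia\cdot\mathsf X}Ae^{-ia\cdot\mathsf X},\qquad\mathsf X=\sum\nolimits_{x\in Z}x\,q_x .
\]
This multiplies each neutral normal-ordered monomial by a phase that is independent of $Z$ and of the lift. So $A\mapsto A(a)$ extends linearly to sums of such operators. It is multiplicative on each $\cA_Z$.

If $H_L(a)$ has a simple ground state with projection $P(a)$, then Kubo's formula for the Hall conductance reads \cite{NTW,AS}
\[
\sigma_L(a)=iL^{-2}\Tr P(a)\bigl[\partial_1P(a),\partial_2P(a)\bigr].
\]
Let $\nu=\frac i{2\pi}\int\operatorname{tr}\mathsf p\,[\partial_1\mathsf p,\partial_2\mathsf p]$ be the Chern number of the Fermi projection $\mathsf p$ of $\Hf$.

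We call $H^\partial$ a \emph{Hamiltonian with boundary} if it is an interaction on $\Lambda_L$ with labels of diameter at most $L/10$, such that none of its terms crosses the line $x_2=\frac12$, and it differs from $H_L$ only by terms within distance $L/8$ of that line. The boundary terms are otherwise arbitrary. In particular, they may be strongly interacting and may depend on the disorder.

\begin{theorem}[Quantisation and bulk-boundary correspondence]\label{thm:hall}
Let $d=2$, let the class be $A$, and assume \eqref{eq:hyp}. For every $\mu\in I$, the following statements hold with probability $1-O(L^{-\infty})$.
\begin{enumerate}
\item[(i)] For all $a\in\R^2$, the ground state of $H_L(a)$ is simple, its gap is at least $e^{-L^{1/4}}$, and
\[
|2\pi\sigma_L(a)-\nu|\le e^{-L^{1/3}} .
\]
\item[(ii)] If $\nu\neq0$, then for every Hamiltonian with boundary $H^\partial$ there is an $a_1\in\R$ at which the two lowest eigenvalues of $H^\partial(a_1,0)$ differ by at most $e^{-L^{1/3}}$.
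\end{enumerate}
\end{theorem}

Note that (i) involves no average over the fluxes or over the disorder. Note also that the gap in (ii) is far smaller than the one guaranteed by (i).

\subsection{Proof of the main theorems}

\subsubsection{Reduction to an admissible system}

\begin{lemma}\label{lem:double}
Under the hypotheses \eqref{eq:hyp}, with suitable $\lambda$ and $\delta_0$, there is a circuit $U_*$ of range $b$, independent of $L$, such that $U_*^*\mathbf HU_*$ is admissible up to a constant, for all large $L$.
\end{lemma}

\begin{proof}
On the doubled Nambu space, put
\[
J_1=\begin{pmatrix}J&0\\0&-J\end{pmatrix},\qquad J_2=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\mathsf O=\exp\bigl(-\tfrac\pi4J_1J_2\bigr).
\]
The complex structures $J_1$ and $J_2$ anti-commute, and both commute with $|\sfh|$. So $\mathsf O$ is orthogonal, and
\[
\mathsf O^{\mathsf T}(\sfh\oplus-\sfh)\mathsf O=|\sfh|J_2 .
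\]
Up to a constant, the quantisation of the right-hand side is $\sum|\sfh|_{\alpha\beta}f_\alpha^*f_\beta$. Here $f_\alpha=\frac12(c_\alpha+ic'_\alpha)$, and $c'_\alpha$ are the auxiliary fields. We take the vacuum of the $f_\alpha$ as our reference state. In class $A$, all of these matrices commute with the charge generator, so all the operators involved are neutral.

The kernels of $J$ and $|\sfh|$ decay exponentially, uniformly in $\mu$ and $L$. Choose $\theta_0\le\frac14$ so small that they are summable against $e^{5\theta_0|x-y|}$ and that \eqref{eq:S} holds for $\sum|\sfh|_{\alpha\beta}f_\alpha^*f_\beta$, with $\gamma=1$. Next, fix a large $t_0$. Let $D_0$ be the truncation of this operator at distance $t_0^2$. Since $|\sfh|\ge2$, it satisfies (A1). The discarded part has $\|\cdot\|_{4\theta_0}\le\frac14e^{-t_0}$.

We approximate $\mathsf O$ in the Banach algebra of kernels with summable weight $e^{4\theta_0|x-y|}$. To do so, truncate $J_1J_2$ to finite range, and split it into boundedly many direct sums of blocks acting on one or two sites. Then apply the Lie product formula, which converges in any Banach algebra, and here uniformly in $L$. Quantising the factors, we obtain a circuit $U_*$, of range $b$ independent of $L$, with
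\[
U_*^*(\Hf+H^{\mathrm{aux}})U_*=\const+D_0+V_0,\qquad\|V_0\|_{4\theta_0}\le\tfrac12e^{-t_0}.
\]

Put $X_0=\{x:\|W_x\|>\lambda\}$. Add to $V_0$ the conjugates by $U_*$ of $V$, of $\tau G$, and of the $W_x$ with $x\notin X_0$. For small $\lambda$, the result satisfies (A2). Put $s_*=\delta^{-1/(44d^2)}$. For small $\delta_0$, we have $s_*\ge\max(t_0,M+b)$, and (A3) and (A4) hold.

It remains to check (A5). An $s$-resonance gives two states of energy at most $E(\mathbf H)+\eta$, where $\eta=e^{-s\log s}$. They are separated by $\frac12$ by an operator $A$ supported in a connected set of at most $(2b+1)^ds$ sites. As $H^{\mathrm{aux}}$ has a gap of at least one, in both states the auxiliary copy is excited with probability at most $\eta$. So we may replace $A$ by its partial expectation in the auxiliary ground state, at a cost $O(\sqrt\eta)$.

The restrictions of the two states to the first copy have energy at most $E(H_L)+\eta$. Hence, Proposition \ref{prp:wegner} applies. It bounds the probability by $e^{C's-s\log s}/\tau$. Since $\tau\ge e^{-s_*}$, this is at most $e^{-s}$ for $s\ge s_*$, provided that $\delta_0$ is small.
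\end{proof}

\subsubsection{Proof of Theorem \ref{thm:loc}}

For $\beta\in\{0.25,\,0.45\}$, choose $k$ with $t_k\le L^\beta<t_{k+1}$. Then $t=t_k$ is at least $L^{\beta-0.01}$. By Theorem \ref{thm:msa}, with probability $1-O(L^{-\infty})$ we have $X_k=\emptyset$ for both values of $\beta$. We work on this event.

The circuit $U=U_*U_k$ has range at most $L^{1/2}$. By \eqref{eq:tail},
\begin{equation}\label{eq:final}
H':=U^*\mathbf HU=\const+D_k+R,\qquad\|R\|_0\le2e^{-t}.
\end{equation}
All labels have diameter less than $L/3$, and those of $D_k$ have diameter at most $L^{0.9}$. Apply Lemma \ref{lem:cut}(b) with $Y=\{y\}$ and $h=t$. The sets $Y_z$ lie in $B(y,2\ell_k)$, and
\begin{equation}\label{eq:site}
H'-E(H')\ \ge\ \int_0^1\bigl(H'-H'^{\,Y_z^c}\bigr)\,dz\ \ge\ \tfrac12e^{-t/100}n_y-e^{-0.9t}.
\end{equation}
Averaging over $y$ gives
\[
H'-E(H')\ge\tfrac12L^{-d}e^{-t/100}Q_\Lambda-e^{-0.9t}.
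\]
Hence, the ground state of $H'$ is simple, its gap is at least $e^{-t/50}$, and its projection is within $e^{-t/3}$ of $\Pi_\Lambda$. Taking $\beta=0.25$ for the gap and $\beta=0.45$ for the distance, we obtain (ii).

For (i), let $L=100r$ and $\beta=0.45$. Couple the disorder so that $H$ and $H_L$ have the same terms among those of diameter at most $10r$ that meet $B(0,r)$. The other terms that meet $B(0,r)$ have total norm $O(r^de^{-10r})$.

Let $\vphi$ be stable in $B(0,r)$, and let $\hat\vphi$ be its product with the ground state of $H^{\mathrm{aux}}$. Then
\[
\hat\vphi\bigl(A^*[H+H^{\mathrm{aux}},A]\bigr)\ge0
\]
for every even or odd $A$ in the doubled algebra of $B(0,r)$. Indeed, expand $A$ into products of homogeneous elements of the two copies. Each of the two contributions is then the trace of a product of two positive semi-definite matrices.

Let $y\in B(0,3r/4)$. By \eqref{eq:kraus}, the integrand in \eqref{eq:site} equals $-\sum_ik_i^*[H',k_i]$. The operators $Uk_iU^*$ are supported in $B(0,r)$. So we may conjugate the second inequality of \eqref{eq:site} back by $U$, replace $H_L$ by $H$, and evaluate it in $\hat\vphi$. We get $\hat\vphi(Un_yU^*)\le e^{-0.8t}$.

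Thus, the projection $\Pi=U\Pi_{B(0,3r/4)}U^*$ satisfies $\hat\vphi(1-\Pi)\le e^{-0.7t}$. Put $\vphi_r(A)=\langle U\Omega,AU\Omega\rangle$. For $A$ and $A'$ as in the statement, $\Pi A\Pi=\vphi_r(A)\Pi$, and $\Pi$ commutes with $A'$. The inequality in (i) follows by Cauchy--Schwarz. Uniqueness follows by taking $A'=1$ and using the Borel--Cantelli lemma.\qed

\subsubsection{Proof of Theorem \ref{thm:hall}}

We work on the same event, and we twist both copies by $a$. Let $U(a)$ be the circuit formed by the twisted gates. Each term of $\mathbf H$, together with the gates that affect it, lies in a set of diameter less than $L/3$. Therefore, by \eqref{eq:final},
\[
U(a)^*\mathbf H(a)U(a)=H'(a)=\const+D_k(a)+R(a).
\]
Twisting preserves norms and labels. It also preserves adaptedness, since $n_x$ commutes with the charge at $x$.

In the proof of Lemma \ref{lem:cut}(b), the inequality $D\ge\Gamma_\Lambda$ was used only through $D^{Y_z}\ge\Gamma_{Y_z}$. For $Y_z\subseteq B(y,2\ell_k)$, the operator $D_k(a)^{Y_z}$ is gauge equivalent to $D_k^{Y_z}$. So \eqref{eq:site} holds for $H'(a)$, for all $a$. It also holds for $H'(a)+W$, whenever $W$ is neutral Hermitian and supported outside $B(y,2\ell_k)$. In particular, the bound on the gap in (i) follows as before. From now on, let $\beta=0.45$.

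\emph{Proof of (i).} Let $\mathbf P(a)$ be the ground-state projection of $\mathbf H(a)$, and let $\tilde P(a)$ be the projection onto $U(a)\Omega$. We have $\|\mathbf P-\tilde P\|\le e^{-t/3}$ for all $a$.

The derivatives of $\mathbf H(a)$ and $U(a)$ up to second order are bounded by a power of $L$, and the gap is at least $e^{-t/50}$. So the derivatives of $\mathbf P$ and $\tilde P$ up to second order are bounded by $e^{t/20}$. By the elementary inequality $\|f'\|_\infty^2\le4\|f\|_\infty\|f''\|_\infty$, the first derivatives of $\mathbf P$ and $\tilde P$ differ by at most $e^{-t/8}$. Hence, their Berry curvatures differ by at most $e^{-t/20}$.

The curvature of $\tilde P$ is zero. Indeed, by Leibniz's rule, $U(a)^*\partial_jU(a)$ is a sum of one term for each gate. Each such term is of the form $A(a)$, where $A$ is a fixed neutral operator whose support has diameter less than $L/3$. As $\langle A(a)\rangle=\langle A\rangle$, the Berry connection $\langle U(a)^*\partial_jU(a)\rangle$ is constant.

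The curvature of $\mathbf P$ is the sum of those of the two copies. The auxiliary ground state is the Slater determinant of the bands $1-\mathsf p$. Its contribution to $2\pi\sigma_L$ is a Riemann sum for the analytic integrand that defines $-\nu$. It therefore equals $-\nu+O(e^{-cL})$. This proves (i).

\emph{Proof of (ii).} Adding $2\pi/L$ to $a_j$ conjugates all twisted operators, including $U(a)$, by the unitary $\exp(\frac{2\pi i}L\sum_xx_jq_x)$. So a family of simple ground states defines a line bundle over the flux torus $\R^2/\frac{2\pi}L\Z^2$. For $H^{\mathrm{aux}}$, its Chern number is $\pm\nu$, by the last paragraph.

Let $\mathsf X_2=\sum_xx_2q_x$, with some choice of integer representatives $x_2$. If a family of lines has the form $e^{ia_2\mathsf X_2}\Psi(a_1)$, then its bundle is trivial. For, a nowhere vanishing section over the circle $a_2=0$ extends to the flux torus by this very formula.

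Suppose that $H^\partial(a_1,0)$ has a gap larger than $e^{-L^{1/3}}$ for all $a_1$. No term crosses the line $x_2=\frac12$. So $H^\partial(a)=e^{ia_2\mathsf X_2}H^\partial(a_1,0)e^{-ia_2\mathsf X_2}$, with the representatives $1\le x_2\le L$. Its ground-state bundle is therefore trivial. It follows that
\[
\mathcal K(a)=U(a)^*\bigl(H^\partial(a)+H^{\mathrm{aux}}(a)\bigr)U(a)=H'(a)+W(a)
\]
has a gap larger than $e^{-L^{1/3}}$, and a ground-state bundle with Chern number $\pm\nu$. The terms of $W(a)$ are supported in the strip $|x_2|\le L/7$.

Now use the representatives $-L/2<x_2\le L/2$ in $\mathsf X_2$, which now refers to both copies. Compare
\[
\mathcal K_1=\mathcal K(a)\qquad\text{and}\qquad\mathcal K_2=e^{ia_2\mathsf X_2}\mathcal K(a_1,0)e^{-ia_2\mathsf X_2}.
\]
They differ only in terms of $R$, and in terms of $D_k$ that cross the line on which the representatives jump. The latter are adapted and lie far from the strip. By \eqref{eq:site}, the expectation of $n_y$ at their sites is at most $e^{-0.8t}$, in the ground states of both $\mathcal K_1$ and $\mathcal K_2$.

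Hence, $\mathcal K_1-\mathcal K_2$ has expectation of modulus at most $e^{-t/2}$ in both ground states. So the ground state of $\mathcal K_2$ has $\mathcal K_1$-energy at most $E(\mathcal K_1)+2e^{-t/2}$. Since $t\ge L^{0.44}$, this excess is smaller than the gap, and the two ground states are not orthogonal, for any $a$. Their bundles are therefore isomorphic. That of $\mathcal K_2$ is trivial, so $\nu=0$.\qed

\subsection{Corollaries to the main theorems}

We first show that Theorem \ref{thm:hall} does describe a plateau. In class $A$, let $\bar n(\mu)$ be the disorder average of the expectation of $q_0$ in the unique ground state. Let $c_0\ge1$ bound $\|\Hf\|_0+2$ for all $\mu\in I$. We take $\lambda\le1$, so that $c_0$ bounds $\|\Hf+V+\tau G\|_0$.

\begin{corollary}[Hall plateau]\label{cor:plateau}
Let the class be $A$, and assume \eqref{eq:hyp}. Let $W_x=v_xq_x$, where the support of the law of $v_x$ contains $[-10c_0,10c_0]$. Then $\bar n$ is continuous and strictly increasing on $I$. For $d=2$ and each $\mu\in I$, we have $2\pi\sigma_L(0)\to\nu$ almost surely. Thus, the Hall conductance equals $\nu/2\pi$ on the whole interval of densities $\bar n(I)$.
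\end{corollary}

\begin{proof}
The last statements follow from Theorem \ref{thm:hall} and the Borel--Cantelli lemma. If $\mu_n\to\mu$, then any limit point of the ground states at $\mu_n$ is a ground state at $\mu$. So continuity follows from uniqueness and dominated convergence. The proof of Theorem \ref{thm:loc}(i) also applies to the ground state of $H_L$. Hence, $\bar n$ is the limit of the mean density on the tori with $L=100r$.

Fix $\mu$ and $0<u\le1$ with $\mu\pm u\in I$. For a Hamiltonian $H_1$ on a set with total particle number $q$, write
\[
S(H_1)=2E(H_1)-E(H_1+uq)-E(H_1-uq).
\]
By the variational principle, $S(H_L)/u$ is at most the difference of the ground-state particle numbers at $\mu+u$ and at $\mu-u$. It therefore suffices to show that $\mathbb E\,S(H_L)\ge cL^d$ for some $c>0$.

Let $\Xi$ be a cube of side $l$, and let $H^0_\Xi$ be the sum of the terms of $\Hf+V+\tau G$ inside it. The function $e(w)=l^{-d}E(H_\Xi^0+wq)$ is within $c_0$ of $\min(0,mw)$. With $n=\lfloor10c_0/u\rfloor$, this gives
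\[
2e(0)-e(nu)-e(-nu)\ge c_0 .
\]
The left-hand side is a positive combination, of total weight $n^2$, of the numbers $l^{-d}S(H^0_\Xi+juq)$ with $|j|<n$. So one of these is at least $c'=c_0/n^2$.

The potential is independent of $G$. With a probability bounded below independently of $L$, all $v_x$ in $\Xi$ lie within $c'/(8m)$ of the corresponding value $ju$. In that case, the sum $H_\Xi$ of all terms inside $\Xi$ satisfies $S(H_\Xi)\ge c'l^d/2$. Call such a cube \emph{soft}.

Fill the torus with disjoint cubes of side $l$. Starting from a ground state of $H_L$, form trial states for $H_L\pm uq$ by replacing the state in each soft cube with a ground state of $H_\Xi\pm uq$. The terms that cross the boundary of a cube have total norm $O(l^{d-1})$. Hence,
\[
S(H_L)\ge\bigl(c'l^d/2-O(l^{d-1})\bigr)\cdot\#\{\text{soft cubes}\}.
\]
Choosing $l$ large and taking expectations completes the proof.
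\end{proof}

\begin{remark}
An example is the Haldane or Hofstadter model with a weak Hubbard repulsion and a truncated Gaussian potential of small variance $w^2$. Here $\delta$ is of order $e^{-c/w^2}$. So the random couplings may be as weak as $\tau=\exp(-e^{c''/w^2})$, for some $c''>0$.
\end{remark}

The multi-scale analysis also covers the opposite regime, in which the potential dominates.

\begin{corollary}[Interacting Anderson model]\label{cor:strong}
Let $V$ be any translation-invariant interaction with $\|V\|_1<\infty$, which may include hopping terms, and let $\tau>0$. Let the $v_x$ be independent and identically distributed, with a bounded density on $[-1,1]$, and independent of $G$. For all sufficiently large $w$, the conclusions of Theorem \ref{thm:loc} hold for
\[
H=V+\tau G+w\sum\nolimits_xv_xq_x,
\]
without the auxiliary copy.
\end{corollary}

\begin{proof}
Put $\theta_0=\frac14$ and $s_*=2t_0$. Choose $u=c\,t_0^{-44d^2}$, with $c$ so small that $X_0=\{x:|v_x|<u\}$ satisfies the probability bound in (A3). Define $t_0$ by $wu=(\|V\|_1+\tau)e^{t_0}$, so that $t_0\to\infty$ as $w\to\infty$.

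Let the reference state be empty where $v_x\ge0$ and full elsewhere, and let $q_x^0\in\{0,m\}$ be its particle number at $x$. Put
\[
D_0=\sum\nolimits_x\max(1,|v_x|/u)\,|q_x-q_x^0|,\qquad W_x=(|v_x|/u-1)\,|q_x-q_x^0|\quad(x\in X_0).
\]
Up to a constant, $H_L/(wu)$ then satisfies (A1)--(A4). The strength of its random couplings is $\tau/(wu)$, which is at least $e^{-s_*}$ for large $w$. So (A5) follows from Proposition \ref{prp:wegner}. The proof of Theorem \ref{thm:loc} now applies with $U_*=1$.
\end{proof}

\section{Discussion}\label{sec:disc}

We have shown that the ground states of classes $A$ and $D$ remain localised, and that the Hall conductance remains quantised, when gap-closing disorder and interactions act together. We close by commenting on the hypotheses.

\subsection{The role of the random couplings}

Some non-degeneracy assumption is indispensable. For instance, let $\Hf=2\sum_xq_x$, $V=0$, and $\tau=0$, and let $W_x=-2q_x$ on the impurity sites. Then the ground state is infinitely degenerate, however small $\delta$ may be.

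The term $\tau G$ enters only through Proposition \ref{prp:wegner}. Our results therefore hold with $\tau=0$ for any disorder for which (A5) can be verified. For a random potential alone, the argument of Proposition \ref{prp:wegner} only excludes near-degeneracies that are detected by the densities $q_x$. Whether (A5) holds in that case is left open.

\subsection{The role of the symmetry class}

In the proof of Proposition \ref{prp:absorb}, we used that a generic cluster has a simple ground state, and that its charge can be carried by a product state. This is so for the symmetry groups of classes $A$ and $D$. With spin-rotation symmetry, or with a time reversal that squares to $-1$, a cluster that binds an odd number of electrons is degenerate by symmetry. Repulsive interactions can favour such local moments, whose mutual couplings would then decide the ground state. We therefore do not expect Theorem \ref{thm:loc} to extend verbatim to the whole of the Tenfold Way.

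\subsection{Ground states and many-body localisation}

Our results concern zero temperature. They say nothing about states of positive energy density, where localisation is believed to be unstable in dimension two and higher \cite{DH}. The difference is visible in the proofs. Proposition \ref{prp:wegner} and Lemma \ref{lem:cut} both rest on the variational principle, and neither has a counterpart in the middle of the spectrum.

\end{document}
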